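\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\K}{\mathcal K}
\newcommand{\Bx}{\mathcal B}
\newcommand{\con}{\leftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Corrections to scaling above the upper critical dimension in Ising Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Mean Field finite size scaling formula for the nearest neighbor Ising model on even tori in every dimension $d\ge5$. Throughout the critical window the error is at most $L^{-1/2}$ times a power of $\log L$. In particular the critical Binder cumulant equals $0.40578\ldots$ up to such an error. In five dimensions $1/2$ is the exponent predicted by the renormalization group. We also obtain power law error bounds for the apparent critical temperature, for the maximum of the connected susceptibility and for the Binder cumulant at this maximum.
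\end{abstract}

\section{Introduction}

In this paper we study how fast a periodic Ising model approaches Mean Field scaling above four dimensions. Br\'ezin and Zinn-Justin \cite{BZ} predicted that the magnetization is governed by a quartic action for the zero mode, with relative corrections of order $L^{2-d/2}$. From this action Parisi and Ruiz-Lorenzo \cite{PR} computed the shift $L^{-d/2}$ of the apparent critical temperature and the Binder cumulant at that temperature, and found agreement with simulations in $d=5$. The slow correction $L^{-1/2}$ has since been studied numerically and at one loop \cite{CORR}.

The quartic limit has been proved for weakly coupled $|\varphi|^4$ models, in the critical window on the hierarchical lattice \cite{MPS} and at the critical point on the torus \cite{PARK}. For the Ising model, Liu, Panis and Slade \cite{LPS} proved that at $\beta_c-{\rm const}\,L^{-d/2}$ the susceptibility has order $L^{d/2}$ and the Binder cumulant stays positive. They stated the quartic limit as a conjecture. We prove this limit for $d\ge5$ with an error term, whose exponent is the predicted one in $d=5$. No small coupling is assumed.

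The next section contains the statement and the known results that we use. We then collect some estimates for random currents and use them to express the energy as a quadratic function of smeared spins. This gives an approximate heat equation for the zero mode, which we compare with the Mean Field solution. We end with the consequences for the observables of \cite{PR} and the conclusions.

\section{The Binder Cumulant at finite size}

Consider spins $\sigma_x=\pm1$ on the torus of even side $L$ and volume $V=L^d$, with weight $\exp(\beta\sum_{xy}\sigma_x\sigma_y+hM)$. The sum runs over nearest neighbor bonds and $M=\sum_x\sigma_x$. We set
\[
t=\beta_c-\beta,\qquad s=tV^{1/2},\qquad X=V^{-3/4}M .
\]
At $h=0$ the Binder cumulant is $B(L,\beta)=\frac12(3-\av{M^4}/\av{M^2}^2)$. Let $\chi_L^{(n)}$ be the $n$th cumulant of $M$ divided by $V$, and put $\chi_L=\chi_L^{(2)}$ and $U_L=-\chi_L^{(4)}/\chi_L^4$. The infinite volume susceptibility is $\chi$. We write $\av{\cdot}_{r,\lambda}$ for the average over one real variable with action $r\Phi^2/2+\lambda\Phi^4/4!$.

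\begin{theorem}\label{main}
Let $d\ge5$ and $a_c=\lim_{t\downarrow0}(t\chi)^{-1}$. There are numbers $\lambda_L$, converging to a positive limit, with the following property. For every $s_0$ there is $C$ such that, for all large even $L$, all $|s|\le s_0$ and all real $j$, at $h=0$,
\begin{equation}\label{thm}
\Big|\log\av{e^{jX}}-\log\av{e^{j\Phi}}_{a_cs,\lambda_L}\Big|\le C\,(1+j^6)\,\frac{(\log L)^C}{L^{1/2}} .
\end{equation}
In particular
\begin{equation}\label{B1}
B(L,\beta_c)=\frac32-\frac{\Gamma(1/4)^4}{16\pi^2}+O\big(L^{-1/2}(\log L)^C\big).
\end{equation}
\end{theorem}

Let $g(x,y)=(1+|x-y|)^{2-d}$, with the maximum norm. We use the following results, valid for $d\ge5$. On $\mathbb Z^d$, for $t\ge0$ \cite{AIZ,DCP},
\begin{equation}\label{K1}
\av{\sigma_x\sigma_y}\le Cg(x,y)e^{-c\sqrt t\,|x-y|},\qquad c/t\le\chi\le C/t .
\end{equation}
On the torus, for $t\ge V^{-1/2}$ and $h=0$ \cite{LPS},
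\begin{equation}\label{K2}
\av{\sigma_x\sigma_y}\le Cg(x,y)+\frac{C}{tV},\qquad 0\le\chi-\chi_L\le \frac{C\chi^3}{V}.
\end{equation}
The second bound is the sum over $x$ of the diagrammatic estimate in Section 2.2 of \cite{LPS}. Finally,
\begin{equation}\label{K3}
U_L\le2\ \hbox{ for all }\beta,\qquad U_L\ge c\ \hbox{ for }CV^{-1/2}\le t\le c .
\end{equation}
The upper bound is the tree diagram bound of \cite{AIZ}. The lower bound follows from the lower bounds on $|\chi_L^{(4)}|$ and $\partial_\beta\chi_L$ in Section 1.4 of \cite{LPS}, because (\ref{K2}) bounds the bubble diagram.

We also use the Lee--Yang theorem, the infrared bound, and the Griffiths, GHS, Lebowitz, Simon--Lieb and Gaussian inequalities (see \cite{FFS}). The last one bounds a correlation by the sum over pairings of products of two point functions. Shlosman's theorem \cite{SHL} says that the zero field Ursell function of order $2n$ has sign $(-1)^{n-1}$.

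\section{Random currents in a box}

Let $R$ be a large integer. The symbol $\lesssim$ denotes an inequality up to a factor $C(\log R)^C$. A quantity is \emph{negligible} if it is smaller than every power of $1/R$. We put
\[
\Lambda_n=[-nR,nR]^d\cap\mathbb Z^d,\qquad \bar\mu=R^{-2}\log^4R,
\]
and assume $-R^{-2}/\log R\le t\le R^{-2}$.

The box $\Bx$ is $\Lambda_5$ with free boundary and no field. Its coupling is $\beta$ on the bonds within $\Lambda_3$ and $\beta-\bar\mu$ on the others. Its two point function is $G$. A subscript $H$ means that the sites of $H$ are deleted, and a quantity vanishes if one of its arguments is deleted. Each site of $\Lambda_1$ has an independent exponential clock of rate one, and $S_\mu$ is the set of sites that have rung by time $\mu\le\bar\mu$. All our measures include the average over the clocks.

Let $T$ be the pointwise product of $g$ and $g*g$, so that $T(x,y)\le C(1+|x-y|)^{1-d}$. For convolutions over $\Bx$, power counting gives
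\begin{gather*}
g*1\lesssim R^2,\qquad g*g\lesssim\min(1,R^2g),\qquad g*g*g\lesssim R,\\
(R^{-2}g)^{*d}\lesssim R^{-d},\qquad T*g\lesssim Rg,\qquad g*T*g\lesssim1 .
\end{gather*}
We use these bounds without further mention. Three more follow from (\ref{K1}).
\begin{itemize}
\item[(i)] $G\le Cg$. For $t<0$, use that $\gamma=\max G/g$ obeys $\partial_\beta\gamma\le CR^2\gamma^2$ by the Lebowitz inequality.
\item[(ii)] $G(x,y)$ is negligible if $y\notin\Lambda_4$ and $|x-y|\ge R$. This is the Simon--Lieb inequality in the box of radius $R/2$ around $y$.
\item[(iii)] The average of $G_{S_{\bar\mu}}(x,y)$ is negligible if $x\in\Lambda_{1/2}$ and $|x-y|\ge R/4d$. Indeed, split each clock among the $2d$ bonds at its site. Then the deleted bonds include an independent random set of bonds of $\Lambda_1$ of density $1-e^{-\bar\mu/d}$. Correlations are concave in each coupling, so we may replace these couplings by their mean $\beta e^{-\bar\mu/d}$ (as in \cite{FG}). Now apply Simon--Lieb around $x$.
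\end{itemize}

\paragraph{Currents.}
A current $n$ assigns a nonnegative integer to each bond. Its weight is $w(n)=\prod_eJ_e^{n_e}/n_e!$, and its sources $\partial n$ are the sites of odd degree. Let $Z_\Bx=\sum_{\partial n=\emptyset}w(n)$. For a list $A$ of sites, counted modulo two, $P^A$ gives weight $w(n_1)w(n_2)/Z_\Bx^2$ to the pairs with $\partial n_1=A$ and $\partial n_2=\emptyset$. Its mass is $\av{\sigma_A}_\Bx$, and $P=P^\emptyset$ is a probability.

Connections and clusters refer to $n_1+n_2$. The cluster of $x$ is $C_x$, and $\K(S)$ is the union of the clusters that meet $S$. Given the currents on $\K=\K(S)$, the rest is a pair of currents on $\Bx\setminus\K$ with the remaining sources. Together with the switching lemma \cite{AIZ}, this gives
\begin{equation}\label{cut}
P^A[F;\,x\con y,\ x\notin\K]=P^{Axy}[F\,G_\K(x,y)]
\end{equation}
for every function $F$ of the clusters that meet $S$.

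For example, $P[z\con w\not\con y]=P[G_{C_y}(z,w)^2]$, and the mean of $G_{C_y}(z,w)$ is $G(z,w)-G(z,y)G(y,w)$. Since $P[z\con w]=G(z,w)^2$, Jensen's inequality gives
\begin{equation}\label{three}
P[z\con w\con y]\le2G(z,w)G(w,y)G(y,z).
\end{equation}

Suppose that $S\supset A$. A configuration on $\K(S)=K$ has the weight of its currents times $(Z_{\Bx\setminus K}/Z_\Bx)^2$. By Griffiths' inequality this weight increases if we delete a set $H$ disjoint from $K$. Let $E$ be an event on these configurations with $P_H^A[E]\le P^A[E]$, for instance the sure event. The weight gained on $E$ is at most the weight lost. Hence, for any function $0\le F\le1$ of these configurations,
\begin{equation}\label{del}
\big|P^A[F;E]-P^A_H[F;E]\big|\le P^A[E;\,\K(S)\cap H\ne\emptyset].
\end{equation}
Equations (\ref{cut})--(\ref{del}) hold on every subgraph of $\Bx$.

\paragraph{Deleting clusters.}
Write $\K_\mu=\K(S_\mu)$ and define
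\begin{align*}
W_H^{xy}(K)&=P_H^{xy}[C_x=K]\,e^{-\mu|K\cap\Lambda_1|},\\
\Gamma_H^\mu(x,y)&=\sum_KW_H^{xy}(K)=P_H[G_{H\cup\K_\mu}(x,y)] .
\end{align*}
We regard $\Gamma^\mu_H$ as a matrix indexed by $\Lambda_1$. It is positive semidefinite, being an average of covariance matrices. By (\ref{del}) and (\ref{cut}),
\begin{equation}\label{lip}
|\Gamma^\mu_H(x,u)-\Gamma^\mu_{H\cup H'}(x,u)|\le\sum_{y\in H'}l(y),
\end{equation}
where $l(y)=G(x,y)G(y,u)\le Cg(x,u)[g(x,y)+g(u,y)]$. The case $\mu=0$ is the same bound for $G_H$. From (\ref{cut}) we also get
\begin{equation}\label{ric}
-\partial_\mu\Gamma_H^\mu(x,y)=\sum_{u\in\Lambda_1}P_H\big[G_{H\cup\K_\mu}(x,u)\,G_{H\cup\K_\mu}(u,y)\big].
\end{equation}
This resembles the equation for the covariance in stochastic localization \cite{ELD}, but here the random system remains a ferromagnet in zero field. The next lemma shows that its fluctuations are small, so that $\mu$ acts as a mass.

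\begin{lemma}\label{conc}
For any sets $H,D$ and any $x,u\in\Lambda_1$,
\begin{multline*}
P_{H\cup D}\Big[\big|G_{H\cup\K_\mu}(x,u)-\Gamma_H^\mu(x,u)\big|\Big]\\
\lesssim \frac{g(x,u)}{R}\Big(1+\sum_{y\in D\cap\Lambda_4}[g(x,y)+g(u,y)]\Big).
\end{multline*}
\end{lemma}

\noindent\emph{Proof.}
The set $\K_\nu$ is a Markov process in $\nu$. In the state $K$, each remaining $z\in\Lambda_1$ adds at rate one a cluster $C_z$ drawn from $P_{H\cup D\cup K}$. Let $f(\nu,K)=\Gamma_{H\cup K}^{\mu-\nu}(x,u)$. We have to bound $f(\mu,\K_\mu)-f(0,\emptyset)$.

If $D$ is empty, $f(\nu,\K_\nu)$ is a martingale from every initial state. For general $D$ its drift is therefore
\[
\sum_{z\in\Lambda_1}(P_{H\cup D\cup K}-P_{H\cup K})\big[f(\nu,K\cup C_z)-f(\nu,K)\big].
\]
By (\ref{lip}) the jump is at most $\sum_wl(w)1_{z\con w}$. Apply (\ref{del}) with $E=\{z\con w\}$ and then (\ref{three}). The drift is at most
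\[
4\sum_{y\in D}\sum_{z\in\Lambda_1}\sum_wG(y,z)G(z,w)G(w,y)\,l(w).
\]
The terms with $y\notin\Lambda_4$ are negligible by (ii). Every other $y$ contributes at most $C(T*l)(y)\lesssim R\,g(x,u)[g(x,y)+g(u,y)]$. By (\ref{three}) the variance of the martingale part grows at a rate at most $C\sum_{w,w'}l(w)T(w,w')l(w')\lesssim g(x,u)^2$. Integration over the time $\mu\lesssim R^{-2}$ proves the lemma. \hfill$\Box$

\section{The energy above the critical dimension}

Place $\Bx$ in a torus of side $L\ge20R$, with coupling $\beta$ and field $h\ge0$. Let $\varphi$ be a number such that
\begin{equation}\label{hyp}
\varphi^2\ge R^{2-d},\quad \varphi\ge hR^2,\quad \av{\sigma_x}\le C\varphi,\quad \av{\sigma_x\sigma_y}\le C\big(g(x,y)+\varphi^2\big),
\end{equation}
and put $\eta=R^{-1}+R^2\varphi^2$. We represent the field by bonds to a ghost site $*$ with $\sigma_*=1$. We set $\varphi_*=1$, and $\varphi_u=\varphi$ for the other sites. With $\Gamma=\Gamma^{\bar\mu}_\emptyset$ and $z,u\in\Lambda_1$, define
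\[
\Omega(z,u)=\bar\mu\,(\bar\mu\Gamma)^d(z,u)\lesssim R^{-2-d},\qquad
\Omega(z,*)=h\sum_{i=0}^d\big((\bar\mu\Gamma)^i1\big)(z)\lesssim R^{-2}\varphi .
\]
The smeared spins are $\Sigma_z=\sum_{u\in\Lambda_1\cup\{*\}}\Omega(z,u)\sigma_u$. Let $pq$ be a bond at the origin and let $\Xi(z,z')=\sum_KW^{pz}(K)\Gamma^{\bar\mu}_K(q,z')$, where $W$ is taken at $\bar\mu$ from now on. In this section we prove
\begin{equation}\label{ope}
\Big|\av{\sigma_p\sigma_q}-c_0-\sum_{z,z'\in\Lambda_1}\Xi(z,z')\av{\Sigma_z\Sigma_{z'}}\Big|\lesssim\eta\varphi^2 ,
\end{equation}
with $c_0$ independent of $L$ and $h$. We do so by moving the sources $p$ and $q$ along their clusters, one at a time. Moving a source by switching is also the basis of the mixing theorem of Aizenman and Duminil-Copin \cite{ADC}. Here the clocks provide the power law error.

\paragraph{Currents on the torus.}
Subtract the couplings of $\Bx$ from those of the torus. We call the remaining bonds, including the ghost bonds, \emph{outer}, and now write $J_e$ for their couplings. A torus current splits into an outer current $k$ and a current $n_1$ on $\Bx$. We add a sourceless current $n_2$ on $\Bx$. On the triples that do not touch $H$ and satisfy $\partial(k+n_1)=A$, apart from the ghost, define
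\[
Q_H^A(k,n_1,n_2)=\frac{w(k)Z_\Bx}{Z_{\rm torus}}\;\frac{w(n_1)w(n_2)}{Z_{\Bx\setminus H}^2}.
\]
The mass is at most $\av{\sigma_A}$, with equality for $H=\emptyset$. Clusters still refer to $n_1+n_2$ only, and the ghost is connected to nothing.

Equations (\ref{cut}) and (\ref{del}) apply at fixed $k$. Moreover, lowering $k_e$ by one on $e=zz'$ gives
\begin{equation}\label{low}
Q_H^A[k_eF(k)]=J_e\,Q_H^{Azz'}[F(k+1_e)],
\end{equation}
where $F$ may also depend on $n_1+n_2$. Below, $\sum_{zz'}$ runs over oriented outer bonds with $z\in\Bx$. By (ii), the bonds that leave $\Bx$ are negligible in $\sum_{zz'}J_{zz'}G(y,z)$ when $y\in\Lambda_4$. The other outer lattice bonds have coupling $\bar\mu$ and do not lie within $\Lambda_3$. For $y\in\Lambda_4$ and any site $v$, the sums over lattice bonds thus satisfy
\begin{equation}\label{out}
\sum_{zz'}J_{zz'}G(y,z)\lesssim1,\qquad
\sum_{zz'}J_{zz'}G(y,z)g(z',v)\lesssim R^{2-d}+R^{-2}1_{y\notin\Lambda_2}.
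\end{equation}
For ghost bonds, $h\sum_zG(y,z)\lesssim\varphi$ for every $y$.

Call a list \emph{separated} if its sites lie in distinct clusters. Let $A,A'$ have at most four sites together, with at most one site of $A$ outside $\Lambda_2$. Then
\begin{equation}\label{wick}
Q_H^{AA'}[A\hbox{ separated}]\lesssim\sum_\pi\varphi^{|A|+|A'|-2|\pi|}\prod_{\{y,z\}\in\pi}g(y,z),
\end{equation}
where $\pi$ runs over the partial pairings of $AA'$ with no pair inside $A$. For $|A|\le1$ this is the Gaussian inequality on the graph with the ghost. Otherwise pick $u\in A\cap\Lambda_2$ and let $A_1=A\setminus u$. By parity, $C_u$ contains a site of $A'$ or an end of an occupied outer bond. By (\ref{low}) and (\ref{cut}), the left side is at most
\[
\sum_{z\in A'}G(u,z)\,Q_H^{A_1(A'\setminus z)}[A_1\hbox{ sep.}]+\sum_{zz'}J_{zz'}G(u,z)\,Q_H^{A_1A'z'}[A_1\hbox{ sep.}].
\]
Induction and (\ref{out}) give (\ref{wick}).

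For $u,v\in\Lambda_1\cup\{*\}$, let $\tilde Q$ be $Q_H^{uv}$ restricted to $u\not\con v$, and let $\Psi_H(u,v)$ be its mass. With $G$ and $g$ equal to zero at the ghost, (\ref{cut}) gives
\begin{equation}\label{psi}
\Psi_\emptyset(u,v)=\av{\sigma_u\sigma_v}-G(u,v).
\end{equation}
Let $D$ be the union of the clusters that contain $u$, $v$ or an end of an occupied outer bond. Let $D^\dagger$ be the union of those among them, other than $C_u$ and $C_v$, that meet $S_{\bar\mu}$ or carry an occupied ghost bond. We claim
\begin{equation}\label{dens}
\begin{aligned}
\Psi_H(u,v)&\lesssim\varphi_u\varphi_v,\\
\tilde Q[y\in C_v]&\lesssim\varphi_u\varphi_v\,g(v,y),\\
\tilde Q[y\in D\setminus(C_u\cup C_v)]&\lesssim\varphi_u\varphi_v\,(\varphi^2+R^{-2}1_{y\notin\Lambda_2})\qquad(y\in\Lambda_4),\\
\tilde Q[y\in D^\dagger]&\lesssim\varphi_u\varphi_v\,\varphi^2 .
\end{aligned}
\end{equation}
The first line is (\ref{wick}). So is the second, since its left side is at most $G(v,y)Q_H^{uy}[u\not\con y]$. For the others, (\ref{wick}) gives
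\[
I(y,z):=Q_H^{uvyz}[u,v,y\hbox{ sep.}]\lesssim\varphi_u\varphi_v\big(\varphi^2+g(z,y)+g(z,u)+g(z,v)\big)
\]
and $I(y,*)\lesssim\varphi_u\varphi_v\varphi$. By (\ref{low}) and (\ref{cut}), the left side of the third line is at most $\sum_{zz'}J_{zz'}G(y,z)I(y,z')$, and (\ref{out}) applies. This also proves the fourth line for $y\in\Lambda_2$. For $y\notin\Lambda_2$ we use instead
\[
\tilde Q[y\in D^\dagger]\le h\sum_zG(y,z)I(y,*)+\bar\mu\sum_{z\in\Lambda_1}G(y,z)I(y,z),
\]
where $\bar\mu G(y,z)\lesssim R^{-d}$ in the last sum.

\paragraph{Moving one source.}

\begin{lemma}\label{arm}
For $x\in\{p,q\}$, $v\in\Lambda_1\cup\{*\}$ and any $H$,
\begin{multline*}
\Big|\Psi_H(x,v)-\sum_{z,u}\Omega(z,u)\sum_KW_H^{xz}(K)\Psi_{H\cup K}(u,v)\Big|\\
\lesssim\varphi\varphi_v\Big(\eta+R^{-2}\sum_{y\in H}(g*g)(x,y)\Big).
\end{multline*}
\end{lemma}

\noindent\emph{Proof.}
Fix the value $K'$ of $C_v$, which is empty if $v=*$. Put $H'=H\cup K'$ and $\Gamma'=\Gamma_{H'}^\mu$. Let $Q_u$ be $Q_H^{uv}$ restricted to $C_v=K'$ and $u\notin K'$. Let $\psi(u)$ be its mass, and let $\psi_\mu(u)=Q_u[u\notin\K_\mu]$. We write $\|\cdot\|$ for the absolute value summed over $K'$. In the first three steps $x$ is any site of $\Lambda_1$.

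\emph{Step 1: concentration.} Let $\K$ be $\K_\mu$, possibly together with some clusters that carry occupied ghost bonds. Then, for $z\in\Lambda_1$,
\begin{equation}\label{step1}
\big\|Q_u\big[\,|G_{H'\cup\K}(x,z)-\Gamma'(x,z)|;\ u\notin\K\big]\big\|\lesssim\eta\,g(x,z)\,\varphi_u\varphi_v .
\end{equation}
To see this, condition on $k$ and on the currents in $D$. The rest is a sourceless pair, so Lemma \ref{conc} applies to $\K\setminus D$. The remaining part of $\K\setminus H'$ lies in $D^\dagger$, and (\ref{lip}) bounds its effect by $\sum_{y\in D^\dagger}l(y)$. Averaging these two bounds with (\ref{dens}) gives (\ref{step1}).

\emph{Step 2: the equation in $\mu$.} By (\ref{cut}),
\[
-\partial_\mu\psi_\mu(x)=\sum_{u\in\Lambda_1}Q_u[G_{H'\cup\K_\mu}(x,u)]=(\Gamma'\psi_\mu)(x)+e_\mu(x),
\]
and (\ref{step1}) gives $\|e_\mu(x)\|\lesssim R^2\eta\varphi\varphi_v$. By (\ref{ric}) and Lemma \ref{conc}, $-\partial_\mu\Gamma'=\Gamma'^2+E_\mu$ with $|E_\mu|\lesssim R^{-1}g*g$. The vector $\delta_\mu=\psi-\mu\Gamma'\psi-\psi_\mu$ therefore obeys
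\[
\partial_\mu\delta_\mu=-\Gamma'\delta_\mu+\mu E_\mu\psi+e_\mu,\qquad\delta_0=0 .
\]
The propagator $\Pi$ of this equation is a contraction in $\ell^2$, because $\Gamma'$ is positive semidefinite. Expand it $d$ times on each side by Duhamel's formula and bound the remainder by Cauchy--Schwarz. This gives $|\Pi(x,y)|\lesssim1_{x=y}+R^{-2}g(x,y)$, uniformly in $K'$. Hence $\|\delta_{\bar\mu}(x)\|\lesssim\eta\varphi\varphi_v$.

\emph{Step 3: the value at $\bar\mu$.} Let $N$ be the total ghost current on $C_x\cap\Lambda_1$. Write $1_{N\ge1}=\int_0^1N\tau^{N-1}d\tau$. Mark each unit of ghost current in $\Lambda_1$ with probability $1-\tau$, and let $\K^\tau$ be $\K_{\bar\mu}$ together with the marked clusters. By (\ref{low}) and (\ref{cut}), the part of $\psi_{\bar\mu}(x)$ with $N\ge1$ equals
\[
h\int_0^1d\tau\sum_{u\in\Lambda_1}Q_*[G_{H'\cup\K^\tau}(x,u)].
\]
By (\ref{step1}) this is $h\psi(*)(\Gamma'1)(x)$, with an error of norm $\lesssim\eta\varphi\varphi_v$.

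If $N=0$, parity forces $C_x$ to contain a site $z\notin\Lambda_1$. By (\ref{cut}), this part has norm at most the average of $\sum_{z\notin\Lambda_1}G_{S_{\bar\mu}}(x,z)$. It is negligible for $x\in\Lambda_{1/2}$ by (iii), and it is always at most one.

\emph{Step 4: iteration.} We have shown that, at $\mu=\bar\mu$,
\[
\psi=\bar\mu\Gamma'\psi+h\psi(*)\Gamma'1+\rho,\qquad \|\rho(x)\|\lesssim\eta\varphi\varphi_v+1_{x\notin\Lambda_{1/2}} .
\]
Apply this $d+1$ times, starting at $x\in\{p,q\}$. By (iii), the terms that leave $\Lambda_{1/2}$ are negligible. In the terms without $\rho$, replace every factor $\Gamma'$ except the first by $\Gamma$. By (\ref{lip}) and the first two lines of (\ref{dens}), this costs at most
\[
\varphi\varphi_v\,R^{-2}\sum_y(g*g)(x,y)\big(1_{y\in H}+g(v,y)\big)
\]
up to logarithms, which is within the stated error. We are left with $\sum_{z,u}\Omega(z,u)\sum_KW_{H'}^{xz}(K)\psi(u)$.

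\emph{Step 5: separating the clusters.} Let $\psi^K(u)$ be the value of $\psi(u)$ when $K$ is deleted from $\Bx\setminus H'$, keeping fixed the weights of $k$ and of the configuration on $K'$. The factors $Z^2$ telescope, so
\[
\sum_{K'}W_{H'}^{xz}(K)\psi^K(u)=W_H^{xz}(K)\Psi_{H\cup K}(u,v).
\]
By (\ref{del}), $|\psi(u)-\psi^K(u)|\le\sum_{y\in K}Q_u[y\in D\setminus C_v]$. By (\ref{cut}),
\begin{equation}\label{visit}
\sum_{K\ni y}W^{xz}_{H'}(K)=P_{H'}\big[G_{H'\cup\K_{\bar\mu}}(x,y)G_{H'\cup\K_{\bar\mu}}(y,z)\big]\le Cg(x,y)g(y,z),
\end{equation}
and this is negligible for $y\notin\Lambda_1$. By (\ref{dens}), replacing $\psi$ by $\psi^K$ costs
\[
\lesssim\sum_{z,u}\Omega(z,u)\varphi_u\varphi_v\sum_{y\in\Lambda_1}g(x,y)g(y,z)\big(g(u,y)+\varphi^2\big)\lesssim R^2\varphi^3\varphi_v .
\]
This proves the lemma. \hfill$\Box$

\paragraph{Moving both sources.}
Apply Lemma \ref{arm} to $\Psi_\emptyset(p,q)$, and then to each resulting $\Psi_K(q,u)$. By (\ref{visit}), the sum over $y\in K$ in the second error contributes $\lesssim\varphi^2R^{-2}g*g*g\lesssim\varphi^2/R$. Thus, up to an error $\lesssim\eta\varphi^2$, the quantity $\Psi_\emptyset(p,q)$ equals
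\[
\sum_{z,u,z',u'}\Omega(z,u)\Omega(z',u')\sum_{K,K'}W^{pz}(K)W_K^{qz'}(K')\,\Psi_{K\cup K'}(u,u').
\]
By (\ref{del}), the last factor differs from $\Psi_\emptyset(u,u')$ by at most $\sum_{y\in K\cup K'}Q^{uu'}[y\in D]$. Again only $y\in\Lambda_1$ matters. Equations (\ref{cut}) and (\ref{low}) bound $Q^{uu'}[y\in D]$ by
\[
G(u,y)\av{\sigma_y\sigma_{u'}}+G(u',y)\av{\sigma_y\sigma_u}+\sum_{ww'}J_{ww'}G(y,w)\av{\sigma_u\sigma_{u'}\sigma_y\sigma_{w'}}.
\]
By the Gaussian inequality and (\ref{out}), its sum against $\Omega(z,u)\Omega(z',u')$ over $u,u'$ is $\lesssim R^{-4}\varphi^4$. By (\ref{visit}), the remaining sum over $y,z,z',K,K'$ is $\lesssim R^6$. The error is therefore $\lesssim R^2\varphi^4$. Together with (\ref{psi}), this proves (\ref{ope}).

\section{The zero mode}

In Mean Field Theory the partition function obeys a heat equation in $\beta$ and $h$ \cite{BRZ}. We now derive such an equation from (\ref{ope}), with an error. To estimate the Taylor coefficients of the error we need analyticity in $h$.

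\begin{lemma}\label{gap}
Let $t>0$ and $h_0=ct^{3/2}$, with $c$ small. The torus partition function has no zero with $|h|\le2h_0$, and $|\av{\sigma_x\sigma_y}|\le Ch_0^{-2}$ for complex $|h|\le h_0$.
\end{lemma}

\noindent\emph{Proof.}
By Lee--Yang it suffices to exclude zeros $h=i\theta$. Consider all systems $\mathcal G$ obtained by erasing lattice or ghost bonds. Let $p_{\mathcal G}$ be the zero field average of $\prod(1+i\sigma_x\tan\theta)$, the product being over the sites with a ghost bond. Take $\theta>0$ below the first zero of all the $p_{\mathcal G}$. Write $\av{\sigma_x}=i\nu_x$, and let $\nu\ge\tan\theta$ be the maximum of $|\nu_x|$ over $x$ and $\mathcal G$.

By Shlosman's theorem the connected two point function has nonnegative Taylor coefficients in $\theta$. Hence $\av{\sigma_x\sigma_y}_{i\theta}\ge\av{\sigma_x\sigma_y}_0-\nu^2$. Restoring a lattice bond multiplies $p_{\mathcal G}$ by
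\[
\frac{1+\av{\sigma_x\sigma_y}_{i\theta}\tanh\beta}{1+\av{\sigma_x\sigma_y}_0\tanh\beta}\ge1-\nu^2 .
\]
Restoring a ghost bond multiplies it by $1-\nu_x\tan\theta\ge1-\nu^2$. In particular no zero is reached while $\nu\le1/2$.

Now use the backbone expansion \cite{AIZ}. Explore a high temperature graph with odd sites $x,*$, starting at $x$. At each site test the untested bonds in a fixed order, the ghost bond first, and follow the first occupied one. Let $\gamma$ be the resulting trail, $n(\gamma)$ its number of sites and $\bar\gamma$ the set of tested bonds. Then
\[
\nu_x=\tan\theta\sum_\gamma\rho(\gamma)\frac{p_{\mathcal G\setminus\bar\gamma}}{p_{\mathcal G}}\le\tan\theta\sum_\gamma\rho(\gamma)(1-\nu^2)^{-(2d+1)n(\gamma)} .
\]
Here $\rho(\gamma)\ge0$ is the zero field backbone weight. The weights of the trails stopped at their first visit to $y$ add up to $\av{\sigma_x\sigma_y}_0$. The weight of a trail is the product of the weights of its pieces, each taken without the bonds tested earlier. Cutting at $k$ first visits gives $\sum_\gamma\rho(\gamma)\binom{n(\gamma)}{k}\le\chi_L^{k+1}$. So $\nu^2\le c/\chi_L$ implies $\nu\le2\chi_L\tan\theta$. By continuity both hold up to $\theta=c'\chi_L^{-3/2}$. Since $\chi_L\le\chi$ for all $t>0$ \cite{LPS}, the first claim follows.

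For $x\ne y$, add fields $b$ and $-b$ at $x$ and $y$, with $|b|<|{\rm Re}\,h|$. By Lee--Yang, $1-\av{\sigma_x\sigma_y}\tanh^2b\ne0$, so $|\av{\sigma_x\sigma_y}|\le C|{\rm Re}\,h|^{-2}$. On the circle $|h|=2h_0$ we have $|h^2+4h_0^2|=4h_0|{\rm Re}\,h|$. The maximum principle for $(h^2+4h_0^2)^2\av{\sigma_x\sigma_y}$ gives the second claim. \hfill$\Box$

\medskip
Suppose that $f$ is analytic and bounded by $R^C$ in the disc of radius $2\rho$, and that $\delta\ge R^{-C}$. Then, for each fixed $n$,
\begin{equation}\label{markov}
|f|\le\delta\hbox{ on }[-\rho,\rho]\quad\Longrightarrow\quad|f^{(n)}|\lesssim\delta\rho^{-n}\hbox{ on }[-\rho,\rho].
\end{equation}
This follows by truncating the Taylor series at degree $C'\log R$ and applying Markov's inequality for polynomials.

Let $F(s,j)=\log\av{e^{jX}}$, so that $j=V^{3/4}h$. Primes will denote derivatives in $j$. By Lee--Yang,
\begin{equation}\label{LY}
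F=\sum_n\log\Big(1+\frac{j^2}{j_n^2}\Big),\qquad 2\sum_nj_n^{-2}=\kappa:=\frac{\chi_L}{\sqrt V},\qquad12\sum_nj_n^{-4}=U_L\kappa^4,
\end{equation}
with real $j_n$. For $j\ge0$ this and (\ref{K3}) give $0\le F'\le\kappa j$ and $|F''|\le\kappa$, as well as $|F'-\kappa j|\le C\kappa^4j^3$ and $|F''-\kappa|\le C\kappa^4j^2$.

\paragraph{The heat equation.}
Put $t_+=\max(t,V^{-1/2})$ and $s_+=\max(s,1)$. For $-s_0\le s\le1$ we assume provisionally that $\kappa\le\kappa_0$, a large constant. We remove this assumption below. It extends the first bound in (\ref{K2}) to this range, with $t_+$ in place of $t$. Indeed, by the Lebowitz inequality, $\gamma=\max\av{\sigma_x\sigma_y}/(g(x,y)+V^{-1/2})$ obeys $\partial_\beta\gamma\le C\chi_L\gamma$. By GHS, the hypotheses (\ref{hyp}) then hold for $t_+\le R^{-2}$ with
\[
\varphi^2=R^{2-d}+h^2/t_+^2+1/(t_+V).
\]

Split each $\Sigma_z$ into a constant, a multiple of $M$ and a combination of nonzero Fourier modes. By translation invariance the last part is uncorrelated with the first two. By the infrared bound and $\Omega(z,u)\lesssim R^{-2-d}$, its variance is $\lesssim R^{-2-d}$. Moreover $\sum\Xi\lesssim R^4$. Put $m=\av{\sigma_x}$ and $\Delta=(\av{M^2}_h-\av{M^2}_0)/V^2$. Subtracting the value at $h=0$ in (\ref{ope}) gives
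\[
V^{-1}\partial_\beta F=\tfrac12\big(\alpha_0\Delta+\alpha_1R^2hm+\alpha_2R^4h^2\big)+\mathcal N+\hbox{error}.
\]
Here $\mathcal N$ comes from the nonzero modes, and the $\alpha_i\lesssim1$ depend only on $R$ and $\beta$.

If $t\ge V^{-1/2}$, then (\ref{K2}) and the bounds after (\ref{LY}) show that $\Delta$, $\chi hm$ and $\chi^2h^2$ differ by $O(\varphi^4/t)$. Otherwise $t_+\le\varphi^2$, and $R^2hm$, $R^4h^2$ and $R^2\Delta/\chi$ are all $O(R^2\varphi^4)$, with $1/\chi=0$ for $t\le0$. Setting $a_R=\alpha_0+\alpha_1R^2/\chi+\alpha_2R^4/\chi^2$, we get in both cases
\begin{equation}\label{heat}
V^{-1}\partial_\beta F=\tfrac12a_R\Delta+\mathcal N+\mathcal R,\qquad|\mathcal N|\lesssim R^{2-d},\qquad|\mathcal R|\lesssim\frac{\varphi^2}{R}+R^2\varphi^4 .
\end{equation}
Both $\mathcal N$ and $\mathcal R$ are even in $h$ and vanish at $h=0$. They are affine combinations of two point functions. By Lemma \ref{gap}, (\ref{markov}) applies to them when $t\ge R^{2-d}$ and $\rho\le h_0/2$.

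We also have
\begin{equation}\label{cont}
|a_R(\beta)-a_R(\beta_c)|\lesssim R^2|t| .
\end{equation}
Only $\alpha_0$ needs an argument. The ratio of partition functions in $P_H^{xz}[C_x=K]$ decreases with $\beta$, while the total mass increases. So $\sum_K|\partial_\beta W_H^{xz}(K)|$ is at most a constant times the $P^{xz}_H$ integral of the total current on $C_x$. Given which currents are zero, odd, or even and positive, each has bounded mean. The sum is therefore at most $CP_H^{xz}[|C_x|]\lesssim R^2g(x,z)$. Thus a derivative costs a factor $R^2$ in the bounds on $\Omega$ and $\Xi$, which proves (\ref{cont}).

\paragraph{The infinite volume coefficient.}
Let $a(\beta)=-\partial_\beta\chi^{-1}$. By the Lebowitz inequality it exists almost everywhere and lies in $[0,2d]$. For $R^{2-d}\le t\le R^{-2}$, differentiate (\ref{heat}) twice at $h=0$. Use (\ref{markov}) with $\rho=h_0/2$ for $\mathcal N$, and with $\rho=ctR^{1-d/2}$ for $\mathcal R$. Letting $L\to\infty$, in integrated form, we find
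\begin{equation}\label{aR}
|a-a_R|\lesssim R^{-1}+R^{2-d}/t .
\end{equation}
With (\ref{cont}) this gives $|a(\beta)-a_R(\beta_c)|\lesssim R^{-1/2}$ whenever $t^{-2/5}\le R\le3t^{-2/5}$. Summing over dyadic scales, we obtain a limit $a_c$, positive by (\ref{K1}), with
\begin{equation}\label{ac}
|a_R(\beta_c)-a_c|\lesssim R^{-1/2},\qquad|a(\beta)-a_c|\le Ct^{1/5}|\log t|^C .
\end{equation}
The existence of $a_c=\lim(t\chi)^{-1}$, without a rate, is due to Panis \cite{PAN}.

We set $a=a_c$ for $t\le0$ and $r(s)=\int_0^sa\,ds'$. For $s>0$ we then have $r=\sqrt V/\chi$, which is comparable to $s$.

\paragraph{The error is nearly quartic.}
Take $R=\lfloor L/20\rfloor$, $\epsilon=L^{-1/2}$ and $-s_0\le s\le1/\epsilon$. Put $\xi=j/s_+$. Equations (\ref{cont})--(\ref{ac}) give $|a-a_R|\lesssim\epsilon/s_+$, and $\sqrt V\varphi^2\le C(\xi^2+1/s_+)$. So (\ref{heat}) becomes
\begin{equation}\label{flow}
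-\partial_sF=\frac a2\,(F''+F'^2-\kappa)+\mathcal E_1+\mathcal E_2,
\end{equation}
where $\mathcal E_1=\sqrt V\mathcal N$ and
\[
|\mathcal E_1|\lesssim\epsilon,\qquad|\mathcal E_2|\lesssim\epsilon\,(\xi^2+1/s_+)^2 .
\]
These bounds alone are too weak to integrate up to $s\approx1/\epsilon$. However, for $s\ge1$ we may use (\ref{markov}) within $\xi^2\le cs$. On that interval it gives
\[
|\partial_\xi^2\mathcal E_1|\lesssim\epsilon/s,\qquad|\partial_\xi^4\mathcal E_2|\lesssim\epsilon,\qquad|\partial_\xi^6\mathcal E_2|\lesssim\epsilon/s .
\]
On the smaller interval $\xi^2\le c/s$ it gives $|\partial_\xi^2\mathcal E_2|\lesssim\epsilon/s$. Let $c_4(s)$ be the coefficient of $\xi^4$ in $\mathcal E_2$ for $s\ge1$, and zero for $s<1$. Then
\begin{equation}\label{err}
|c_4|\lesssim\epsilon,\qquad|\mathcal E_1+\mathcal E_2-c_4\xi^4|\lesssim\frac{\epsilon}{s_+}(1+\xi^6)\quad\hbox{for all real }\xi .
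\end{equation}
For $s\ge1$ and $\xi^2\le cs$ this is Taylor's formula. In the other cases it follows directly from the bounds on $\mathcal E_1$ and $\mathcal E_2$.

\paragraph{Comparison with Mean Field.}
We absorb $c_4$ in a running quartic coupling. Let $s_1=\epsilon^{-1}(\log L)^{-C_1}$ and define
\[
\lambda(s_1)=U_L(s_1),\qquad\partial_s\lambda=24\,c_4\,(r/s)^4,\qquad\lambda_L=\lambda(1).
\]
For large $C_1$ the total variation of $\lambda$ tends to zero, so $c\le\lambda\le3$ by (\ref{K3}).

Let $F_0=\log\av{e^{j\Phi}}_{r,\lambda}$, and let $m_n(j)$ be the moments of $\Phi$ in the field $j$. Then $F_0$ obeys the analogue of (\ref{flow}), with $\partial_s\lambda\,[m_4(j)-m_4(0)]/24$ in place of $\mathcal E_1+\mathcal E_2$. Integration by parts gives
\[
rm_n=jm_{n-1}+(n-1)m_{n-2}-\lambda m_{n+2}/6 .
\]
All the moments are nonnegative for $j\ge0$. For $s\ge1$ this gives first $|m_n|\le C(1+|\xi|^n)$ and then
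\begin{equation}\label{mom}
m_n=(j/r)^n+O\big((1+|\xi|^{n+2})/s\big).
\end{equation}
By (\ref{err}) and (\ref{mom}), the difference $\delta F=F-F_0$ satisfies
\[
-\partial_s\delta F=\frac a2\big[\delta F''+(F'+F_0')\,\delta F'\big]+c(s)+\mathcal E,\qquad|\mathcal E|\lesssim\frac\epsilon{s_+}(1+\xi^6),
\]
where $c(s)$ does not depend on $j$.

At $s=s_1$, both $F$ and $F_0$ equal
\[
\frac{j^2}{2r}-\frac{\lambda}{24}\Big(\frac jr\Big)^4+O\Big(\frac{1+\xi^6}{s_1}\Big).
\]
For $F_0$, integrate $m_1=j/r-\lambda m_3/6r$ using (\ref{mom}). For $F$, use (\ref{LY}), with $j_n^2\ge cs_1^3$ from Lemma \ref{gap} and $r\kappa=1+O(s_1^{-2})$ from (\ref{K2}).

Let $Y$ be the diffusion with drift $a(F'+F_0')/2$ and variance rate $a$, started from $j$ at a time $s\in[-s_0,s_0]$. It\^o's formula gives
\[
\delta F(s,j)=\mathbb E\Big[\delta F(s_1,Y_{s_1})+\int_s^{s_1}\mathcal E(s',Y_{s'})\,ds'\Big]+\int_s^{s_1}c(s')\,ds' .
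\]
Up to time one the drift is at most $C|Y|$. Later it is at most $a|Y|/r$, because $\kappa\le1/r$ and $|m_1|\le|j|/r$. Thus after time one $Y/r$ drifts towards zero, and its total quadratic variation is at most $\int_1^\infty a\,r^{-2}ds'\le C$. Hence $\mathbb E(Y_{s'}/s'_+)^6\le C(1+j^6)$, and the expectation above is
\[
\lesssim(1+j^6)\,(1/s_1+\epsilon\log s_1)\lesssim\epsilon\,(1+j^6).
\]
Since $\delta F(s,0)=0$, the integral of $c$ is also $\lesssim\epsilon$. By (\ref{ac}) and (\ref{err}) we may replace $(r,\lambda)$ by $(a_cs,\lambda_L)$ within the same error. This proves (\ref{thm}).

The function $e^F-e^{F_0}$ is bounded for complex $|j|\le2$. So (\ref{markov}) gives, for each fixed $n$,
\begin{equation}\label{moments}
\big|\av{X^n}-\av{\Phi^n}_{a_cs,\lambda_L}\big|\lesssim L^{-1/2}.
\end{equation}
In particular $\kappa\le C(s_0)+o(1)$, where $C(s_0)$ does not depend on $\kappa_0$. Take $\kappa_0$ larger than $C(s_0)+1$ and than the bound on $\kappa$ at $s=1$. For large $L$ the continuous function $\kappa(s)$ cannot reach $\kappa_0$ as $s$ decreases to $-s_0$. This removes the provisional assumption.

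\paragraph{Convergence of the coupling.}
For $s_1V^{-1/2}\le t\le t_0$, with $t_0$ small, use (\ref{heat}) with $R=\lfloor\min(t^{-2/5},L/20)\rfloor$. By (\ref{aR}), $a_R$ is bounded. For $|h|\le h_0$ we have $|\mathcal N+\mathcal R|\lesssim tR^{-1/2}\le Ct^{1+1/d}$. Also $|\chi_L^{(6)}|\le Ct^{-7}$, by (\ref{LY}) and Lemma \ref{gap}. With $\delta=t^{1/2d}+s^{-2}$, the second and fourth derivatives at $h=0$ are, by (\ref{markov}),
\[
\partial_\beta\chi_L=a_R\chi_L^2+O(\delta t^{-2}),\qquad\partial_\beta\chi_L^{(4)}=4a_R\chi_L\chi_L^{(4)}+O(\delta t^{-5}).
\]
Hence $|\partial_\beta U_L|\le C\delta/t$, and $|\lambda_L-U_L(t_0)|\le Ct_0^{1/2d}+o(1)$. For fixed $t_0$, $U_L(t_0)$ converges, by Lemma \ref{gap} and Vitali's theorem for the pressure. So $\lambda_L$ is a Cauchy sequence, and it is bounded below by $c$.

\section{Results in $d\ge5$}

Let $f(x)$ be the Binder cumulant of the action $x\Phi^2/2+\Phi^4/4!$, and let $v(x)$ be the variance of $|\Phi|$ for this action. Equation (\ref{moments}) gives, uniformly in the window,
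\begin{equation}\label{binder}
B(L,\beta)=f(x)+O\big(L^{-1/2}(\log L)^C\big),\qquad x=a_c\lambda_L^{-1/2}\,tL^{d/2}.
\end{equation}
At $x=0$ we have $\av{\Phi^4}/\av{\Phi^2}^2=\Gamma(1/4)^4/8\pi^2$. This gives (\ref{B1}) and completes the proof of Theorem \ref{main}.

The apparent critical temperature of \cite{PR} maximizes the connected susceptibility $\sqrt V(\av{X^2}-\av{|X|}^2)$. To treat $|X|$ we show that, for some $\theta>0$,
\begin{equation}\label{abs}
\av{|X|}=\av{|\Phi|}_{a_cs,\lambda_L}+O(L^{-\theta}).
\end{equation}
Let $\mathcal Z$ and $\mathcal Z_0$ be the two Laplace transforms in (\ref{thm}). Their logarithms differ by at most $L^{-1/4}$ for real $|j|\le L^{1/30}$, and $|\mathcal Z_0(j)|\le Ce^{C|j|^{4/3}}$. Put $k_0=(\delta\log L)^{3/4}$, with $\delta$ small. Then $|\mathcal Z-\mathcal Z_0|$ is at most $L^{C\delta}$ in the disc of radius $2k_0$, and at most $L^{C\delta-1/4}$ on its real diameter. By the two constants theorem it is at most $L^{-c}$ for $|j|\le k_0$.

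For $k\ge k_0$ let $j=(i+\delta')k$, with $\delta'$ small. Shifting the contour of $\Phi$ by a small multiple of $ik^{1/3}$ gives $|\mathcal Z_0(j)|\le Ce^{-ck^{4/3}}$. The function $\mathcal Z_0$ also has a product of the form (\ref{LY}) \cite{SG}. Both logarithms are therefore analytic and $O(|j|^2)$ in the sector $|\arg j|\le\pi/2-\delta'/2$. Apply the two constants theorem to their difference, in the part of the sector with modulus between $k/2$ and $2k$. It gives $|\mathcal Z(j)|\le e|\mathcal Z_0(j)|$ for $k\le L^{c'}$. By the product formulas, both moduli decrease when $j$ is replaced by $ik$.

Thus $|\mathcal Z(ik)-\mathcal Z_0(ik)|\le L^{-c}\min(1,k^2)$ for $|k|\le L^{c'}$, the factor $k^2$ coming from the Schwarz lemma. The formula $\av{|X|}=\frac2\pi\int_0^\infty(1-\mathcal Z(ik))k^{-2}dk$ now gives (\ref{abs}).

Let $\beta_c(L)$ maximize the connected susceptibility over $\beta\le\beta_c+s_0L^{-d/2}$, with $s_0$ large and fixed. The maximum lies in the window, because $\chi_L\le C\sqrt V/s_0$ for $s\ge s_0$. The function $v$ is positive and real analytic, and it tends to zero at $\pm\infty$. It therefore has finitely many maximizers, each of finite order. By (\ref{moments}) and (\ref{abs}), for one such maximizer $x_*$ and a possibly smaller $\theta>0$,
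\begin{align}
\beta_c(L)&=\beta_c-a_c^{-1}\lambda_L^{1/2}\big(x_*+O(L^{-\theta})\big)L^{-d/2},\\
\chi_{\rm max}&=\lambda_L^{-1/2}\big(v(x_*)+O(L^{-\theta})\big)L^{d/2},\\
B(L,\beta_c(L))&=f(x_*)+O(L^{-\theta}).
\end{align}
The numerical evaluation of the zero mode integrals in \cite{PR} gives $f(x_*)\approx0.742$.

\section{Conclusions}

We have derived the zero mode scaling function from the Ising Hamiltonian in every dimension $d\ge5$. The corrections to the moments and to the Binder cumulant are at most $L^{-1/2}$, up to logarithms. The Mean Field formulas of \cite{PR} at the apparent critical temperature hold with a power law error, whose exponent we have not computed.

In five dimensions the exponent $1/2$ agrees with the prediction of \cite{BZ}. We have proved only the upper bound, so the existence of a nonzero $L^{-1/2}$ term remains a prediction. For $d\ge6$ the corrections are expected to be smaller than our bound.

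\end{document}
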